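# Almost Optimal Exact Distance Oracles and Labels for Minor-Free Graphs

Claude

*Autonomous unpublished manuscript*

## Abstract

The distances of a tree can be encoded with polylogarithmically many bits per vertex and decoded in constant time. For planar graphs, a long sequence of papers led to exact distance oracles with $n^{1+o(1)}$ space and $\log^{2+o(1)}n$ query time [STOC '19, SODA '21]. For graphs excluding a fixed minor $K_h$, the smallest known oracles with polylogarithmic query time use $n^{2-\Theta(1/h)}$ space [SODA '24, SODA '25].

We close this gap. Every weighted directed $K_h$-minor-free graph has an exact distance oracle with $n^{1+o(1)}$ space and $\log^{1+o(1)}n$ query time. For every fixed $\varepsilon>0$, it also has one with $O(n^{1+\varepsilon})$ space and $O(\log n)$ query time. These bounds improve on the known ones even for planar graphs.

The same method gives distance labels of $\tilde O(\sqrt n)$ words that are decoded in $O(\log n)$ time. This length is optimal up to logarithmic factors.

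## 1 Introduction

An *exact distance oracle* is a data structure that reports the distance between any two vertices of a graph. A *distance labeling scheme* is its distributed form: the data is divided into one label per vertex, and a query reads only two labels. In both settings the aim is to combine small space with fast queries.

For trees this aim has been reached. Following [25, 16], Freedman, Gawrychowski, Nicholson and Weimann [15] gave labels of $(1/4+o(1))\log^2 n$ bits with constant query time, matching the lower bound of [3]. Polylogarithmic labels also exist for graphs of bounded treewidth [16]. Every minor-closed class of unbounded treewidth contains all planar graphs, and weighted planar graphs need labels of $\Omega(\sqrt n)$ bits [16].

This leaves two questions for the remaining minor-closed classes. Can an oracle, which may share data between vertices, still be nearly as small and fast as for trees? Can labels of nearly optimal length still be decoded quickly? We answer both positively.

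**Oracles for planar graphs.** Cabello [6] introduced Voronoi diagrams as a tool for distance problems in planar graphs. They gave oracles with $O(\log n)$ query time and space $O(n^{5/3})$ [9], and then $O(n^{3/2})$ [17]. Charalampopoulos, Gawrychowski, Mozes and Weimann [8] reached almost linear space by using the diagrams recursively. Long and Pettie [22] obtained $n^{1+o(1)}$ space with $\log^{2+o(1)}n$ query time, and $\tilde O(n)$ space with $n^{o(1)}$ query time; see also [7]. Mozes and Prigan [23] recently showed how to construct such oracles in $n^{1+o(1)}$ time.

These constructions depend on planarity. In particular, they use separators whose vertices lie on few faces, and the almost optimal ones use multiple-source shortest path structures for those faces.

**Oracles for minor-free graphs.** Le and Wulff-Nilsen [21] used VC-dimension arguments to obtain subquadratic oracles with logarithmic query time for unweighted $K_h$-minor-free digraphs. Karczmarz and Zheng [20] extended this to weighted digraphs. The space in both results is $n^{2-\Theta(1/h)}$, and to our knowledge these are the best previous bounds. In Section 4 we prove the following.

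**Theorem 1.1.** *Fix $h$. For every integer $t\ge1$, every weighted $n$-vertex $K_h$-minor-free digraph has an exact distance oracle that uses $O(n^{1+1/t}\log^4 n)$ words and answers queries in $2^{O(t)}\log n$ worst-case time.*

A constant $t$ gives $O(n^{1+\varepsilon})$ space and $O(\log n)$ time. A slowly growing $t$ gives $n^{1+o(1)}$ space and $\log^{1+o(1)}n$ time. Taking $t=\lceil\log n/\log\log n\rceil$ gives $\tilde O(n)$ space and $n^{o(1)}$ time.

The outline of a query comes from the planar oracles. As in [8], the query crosses a short sequence of separators. As in [17], a binary search over cuts made of shortest paths determines where to cross each separator. As in [22], this search makes no recursive calls and leaves only a constant number of candidates. Cuts made of shortest paths go back to [28, 1]. We build ours from tree-cotree decompositions [12], and we treat vortices in the manner of [1, 11].

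The new ingredient is the method for deciding which side of a cut contains the target $v$. Let $U$ be a union of a few shortest paths with a common source. In $t^{O(1)}$ time, we find an arc that leaves $U$ and from which $v$ can be reached without returning to $U$. This procedure uses only distances and nearest common ancestors, and needs no embedding. The side of $v$ is then read from that one arc. As a result, our separators can be arbitrary vertex sets, and we need no multiple-source shortest path structure.

Our preprocessing takes expected polynomial time, and we make no attempt to match [23]. We also do not obtain $\tilde O(n)$ space and polylogarithmic query time simultaneously.

**Labeling schemes with fast decoding.** Separators give minor-free graphs distance labels of $\tilde O(\sqrt n)$ words [16, 2], but the decoder scans an entire separator. In Section 5 we combine our search with labels for shortest path trees to avoid the scan.

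**Theorem 1.2.** *Fix $h$. Weighted $n$-vertex $K_h$-minor-free digraphs have an exact distance labeling scheme with labels of $\tilde O(\sqrt n)$ words and $O(\log n)$ query time.*

For $h\ge5$ and polynomially bounded weights, the length is optimal up to logarithmic factors [16]. The table compares our bounds with the earlier ones.

| Structure | Graphs | Space | Query time | Source |
|---|---|---|---|---|
| Oracle | planar | $O(n^{3/2})$ | $O(\log n)$ | [17] |
| Oracle | planar | $n^{1+o(1)}$ | $\log^{2+o(1)}n$ | [22, 7] |
| Oracle | $K_h$-minor-free | $n^{2-\Theta(1/h)}$ | $O(\log n)$ | [21, 20] |
| Oracle | $K_h$-minor-free | $O(n^{1+\varepsilon})$ | $O(\log n)$ | Theorem 1.1 |
| Oracle | $K_h$-minor-free | $n^{1+o(1)}$ | $\log^{1+o(1)}n$ | Theorem 1.1 |
| Oracle | $K_h$-minor-free | $\tilde O(n)$ | $n^{o(1)}$ | Theorem 1.1 |
| Labels | $K_h$-minor-free | $\tilde O(\sqrt n)$ each | $\tilde O(\sqrt n)$ | [16, 2] |
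| Labels | $K_h$-minor-free | $\tilde O(\sqrt n)$ each | $O(\log n)$ | Theorem 1.2 |

## 2 Preliminaries

We use the word RAM with words of $\Omega(\log n)$ bits. Arc weights are nonnegative integers that fit in $O(1)$ words. The distance from $u$ to $v$ is $d(u,v)$. Minors and tree decompositions refer to the underlying simple undirected graph. Hidden constants may depend on $h$, but not on $t$.

**Tree decompositions.** We write $Z_a$ for the bag of a node $a$. Every vertex $v$ has a fixed *home*, which is a node whose bag contains $v$. If $a'$ is a neighbor of $a$, the *branch of $a$ at $a'$* is the component containing $a'$ after $a$ is deleted. We use two standard facts.

- **(T1)** If $a$ is on the tree path between nodes $b$ and $c$, then every path between $Z_b$ and $Z_c$ meets $Z_a$. If the edge $aa'$ is on that tree path, then every such path meets $Z_a\cap Z_{a'}$.
- **(T2)** If a path $P$ avoids $Z_a$, then all bags meeting $P$ lie in one branch of $a$, say at $a'$. Every vertex of $Z_a$ adjacent to $P$ belongs to $Z_{a'}$.

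The *torso* of a node is the graph induced by its bag, with the intersection with each neighboring bag completed to a clique.

**Almost embeddable graphs.** A graph is *$\kappa$-almost embeddable* if, after deleting at most $\kappa$ vertices called *apices*, it is an edge-disjoint union $G_0\cup G_1\cup\dots\cup G_p$ with $p\le\kappa$ and the following properties.

- $G_0$ is embedded in a surface of Euler genus at most $\kappa$.
- The *vortices* $G_1,\dots,G_p$ are pairwise vertex-disjoint. They are assigned disjoint closed disks whose interiors avoid $G_0$.
- The disk of $G_j$ meets $G_0$ exactly in the common vertices $w_1,\dots,w_m$ of $G_0$ and $G_j$, in this cyclic order. The graph $G_j$ has a path decomposition $Y_1,\dots,Y_m$ with $w_i\in Y_i$ and $|Y_i|\le\kappa$.

We call the $w_i$ *rim vertices*.

**Theorem 2.1** (Robertson and Seymour [27]). *For every $h$ there is a $\kappa$ such that every $K_h$-minor-free graph has a tree decomposition whose torsos are all $\kappa$-almost embeddable.*

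Such a decomposition can be computed in polynomial time [10]. Conversely, $\kappa$-almost embeddable graphs exclude a complete minor whose order depends only on $\kappa$ [19].

**Normal graphs.** We call a weighted digraph *normal* if it satisfies the following conditions.

1. It is connected, every edge is present in both directions, and all weights are positive. Any two vertices $u,v$ are joined by a unique shortest path $\pi(u,v)$.
2. Its underlying graph is $G_0\cup\dots\cup G_p$ with $p=O(1)$. There is a simple triangulation $M$ of a connected orientable surface of genus $O(1)$, with pairwise nonadjacent *centers* $c_1,\dots,c_p$, such that $G_0=M-\{c_1,\dots,c_p\}$.
3. The vortices $G_1,\dots,G_p$ are pairwise vertex-disjoint. The common vertices $w_1,\dots,w_m$ of $G_0$ and $G_j$ are neighbors of $c_j$ and occur around it in this order. The graph $G_j$ has a path decomposition $Y_1,\dots,Y_m$ with $w_i\in Y_i$ and $|Y_i|=O(1)$.

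The centers are not vertices of the digraph. The edges $c_jw_i$ are called *spokes*. Normal graphs are $O(1)$-almost embeddable.

**Lemma 2.2.** *It suffices to prove Theorems 1.1 and 1.2 for normal graphs.*

*Proof.* Apply Theorem 2.1 and contract every tree edge for which one bag contains the other. This adds no edge to any remaining torso, and leaves at most $n$ nodes. Neighboring bags intersect in a clique of a torso, hence in $O(1)$ vertices. The total size of the bags is therefore $O(n)$.

Take a centroid decomposition of the decomposition tree. Let $c$ be one of the $O(\log n)$ centroid ancestors of the home of $v$. If $v\in Z_c$, set $\Gamma_c(v)=\{v\}$. Otherwise set $\Gamma_c(v)=Z_c\cap Z_{c'}$, where $c'$ is the neighbor of $c$ toward the home of $v$. We store with $v$ these sets and its distances to and from their vertices.

Given $u$ and $v$, we find the lowest common centroid ancestor $c$ of their homes in $O(\log n)$ time. It lies on the tree path between the homes, so (T1) and (T2) give
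$$d(u,v)=\min_{y\in\Gamma_c(u),\ y'\in\Gamma_c(v)}\bigl(d(u,y)+d(y,y')+d(y',v)\bigr).$$
It remains to answer $O(1)$ queries within one bag.

For each edge $yy'$ of a torso, create an arc of weight $d(y,y')$ if this distance is finite, and do the same in the other direction. The weighted torso preserves all distances within its bag, because by (T2) every excursion from the bag has ends that are adjacent in the torso. Each vertex of the torso stores its distances to and from the apices. This accounts for paths through apices, and we delete them.

We make the remaining graph normal in three steps.

First, if the surface is nonorientable, we pass to its orientable double cover. Each disk lifts to two disks, and each of these receives a copy of the vortex. A distance $d(y,y')$ is the minimum of the distances from one fixed lift of $y$ to the two lifts of $y'$.

Second, we put a center in each disk and join it to the rim vertices. We add paths through new vertices to make the embedding connected and cellular. We then triangulate every face using a ring of new vertices and one new vertex inside the ring. This gives a simple triangulation $M$ of linear size. We also join every non-rim vertex of a vortex to the rim vertex of one bag containing it. All new arcs, including missing reverse arcs, receive a weight larger than the sum of the old weights. Finite distances are preserved, and formerly infinite distances remain recognizable.

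Third, let $N$ be the number of vertices. We multiply all weights by $N^6$ and add independent random integers from $[1,N^4]$. By the isolation lemma [24], all shortest paths are unique with probability $1-O(1/N)$. We repeat until they are. The earlier distances are recovered by rounding.

The resulting normal graphs have total size $O(n)$, which gives the reduction for oracles. For labels, a vertex $v$ stores, for each vertex of each $\Gamma_c(v)$, the apex distances and the labels of its at most two lifts. This costs a factor of $O(\log n)$ in length. ∎

From now on, $G$ is a normal graph with $n$ vertices. It has $O(n)$ edges.

**A shallow decomposition.** The oracle uses a tree decomposition of small height whose bags have a small sum of squared sizes.

**Lemma 2.3.** *Let $b\ge1$ be an integer and $\rho=2^b$. Then $G$ has a rooted tree decomposition of height $H=O(1+(\log n)/b)$, with at most $\rho$ children per node, such that*
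$$\sum_a|Z_a|^2=O(H\rho\, n\log^2 n).$$

*Proof.* Since $G$ excludes a fixed minor, a subgraph with $m$ edges has treewidth $O(\sqrt m)$ [2], and hence branchwidth $O(\sqrt m)$ [26]. Thus any set of $m\ge2$ edges splits into two sets, each of at most $2m/3$ edges, that share $O(\sqrt m)$ vertices.

Split $E(G)$ recursively in this way, and call the resulting edge sets *pieces*. Pad the recursion by giving a single edge one child equal to itself, until all leaves have a common depth divisible by $b$.

Let $\partial P$ be the set of vertices incident with both an edge in the piece $P$ and an edge outside it. Define
$$\beta_i=\Bigl(\sum_{P\text{ at depth }i}|\partial P|^2\Bigr)^{1/2}.$$
When $P$ is split, the boundaries of its children consist of the $O(\sqrt{|P|})$ shared vertices and two disjoint subsets of $\partial P$. The pieces at each depth partition $E(G)$. The triangle inequality therefore gives $\beta_{i+1}\le\beta_i+O(\sqrt n)$. Splits occur at only $O(\log n)$ depths, so $\beta_i=O(\sqrt n\log n)$.

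Keep only the depths divisible by $b$. The bag of a leaf consists of the two ends of its edge. The bag of an inner node is the union of the boundaries of its at most $\rho$ children. The nodes whose bags contain $v$ form exactly the minimal subtree connecting the leaves of the edges at $v$. Hence this is a tree decomposition. By Cauchy–Schwarz, every level contributes $O(\rho n\log^2n)$ to the sum. ∎

## 3 Searching a Separator

Let $u$ be a source and let $S$ be a set of vertices, called *sites*. Given a target $v$ such that $\pi(u,v)$ meets $S$, we want $O(1)$ sites that include the first site on $\pi(u,v)$. This section develops the part of the search that is common to the oracle and the labels.

### 3.1 Cuts and Exits

For every vortex vertex $y$, fix an index $\ell(y)$ with $y\in Y_{\ell(y)}$, choosing $\ell(w_i)=i$ for rim vertices. Assign to every vertex $y$ of $G$ a triangle $\operatorname{tri}(y)$ of $M$. The triangle is incident with $w_{\ell(y)}$ if $y$ is in a vortex, and with $y$ otherwise. Each triangle is assigned to $O(1)$ vertices.

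Whenever we store an arc, we include its ends and, for an end in a vortex, that vortex and its index $\ell$. For an arc of $G_0$ we also include its *ports*, which are its positions in the clockwise orders of $M$ around its ends. All of this takes $O(1)$ words.

For a vertex set $X$, the *fan* from $u$ to $X$ is
$$U=\bigcup_{x\in X}\pi(u,x).$$
Since shortest paths are unique, $U$ is a tree, and $z\in U$ implies $\pi(u,z)\subseteq U$.

Let $v\notin U$. An *exit for $v$* is an arc $zz'$ such that $z\in U$ and some path from $z'$ to $v$ avoids $U$. An *exit record* consists of such an arc, a vertex $x\in X$ with $z\in\pi(u,x)$, the distance $d(u,z)$, and the at most two arcs of $\pi(u,x)$ incident with $z$.

**Lemma 3.1.** *For every source $u$ there is a tree $C_u$ of maximum degree three, whose nodes are the triangles of $M$, with the following property. Let $\varphi$ be an edge of $C_u$. Color the two components of $C_u-\varphi$ black and white, and give each vertex $y$ of $G$ the color of $\operatorname{tri}(y)$. Then there is a fan $U_\varphi$ from $u$ to a set $X_\varphi$ of $O(1)$ vertices such that:*

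1. *The two ends of every path avoiding $U_\varphi$ have the same color.*
2. *Using $O(1)$ stored words, the color of any $v\notin U_\varphi$ can be computed in constant time from an exit record for $v$.*

*Proof.* Define a rooted spanning forest $F$ of $M$. The parent edge of a rim vertex is its spoke. The parent edge of a vertex $y\ne u$ of $G$ that is in no vortex is the last edge of $\pi(u,y)$, which belongs to $G_0$. The roots are the centers, together with $u$ if it is in no vortex.

Thus the $F$-path from a vertex $y$ of $G_0$ to its root follows $\pi(u,y)$ backward. If it meets a rim vertex, it takes that vertex's spoke and stops. Otherwise it ends at $u$.

The boundary of a nonempty proper set of triangles is a nonempty subgraph with all degrees even, so it is not contained in $F$. Hence the dual of $M$ stays connected after deleting the edges dual to $F$. Let $C_u$ be a spanning tree of what remains. We identify each dual edge with its primal edge.

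Let $L$ be the set of edges in neither $F$ nor $C_u$. If $M$ has genus $g$ and $F$ has $q$ roots, Euler's formula gives $|L|=2g+q-1=O(1)$.

*The fan.* Fix $\varphi$, and let $B$ be the subgraph formed by the edges of $M$ that separate triangles of different colors. Its degrees are even, and its edges lie in $F\cup L\cup\{\varphi\}$.

Start at any edge of $B\cap F$ and descend in $F$ along edges of $B$ as far as possible. By parity, the vertex reached is incident with an edge of $L\cup\{\varphi\}$. Therefore $B$ is covered by $L\cup\{\varphi\}$ and the $O(1)$ paths of $F$ from the ends of these edges to their roots. In particular, $B$ has maximum degree $O(1)$ and contains $O(1)$ rim vertices.

Call an index $i$ of a vortex *mixed* if $w_i\in B$, or if an edge of $B$ leaves the center strictly between the spokes to $w_i$ and $w_{i+1}$. There are $O(1)$ mixed indices. On an interval of unmixed indices, all the vertices $w_i$ have the same color.

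Let $X_\varphi$ consist of $u$, the ends in $G$ of the edges of $L\cup\{\varphi\}$, and the vertices of all bags $Y_i$ with $i$ mixed. Set
$$K=X_\varphi\cup\bigl(V(B)\cap V(G)\bigr).$$
The description of the paths of $F$ shows that $K\subseteq U_\varphi$.

*Part 1.* We prove that adjacent vertices $y,y'\notin K$ have the same color. If $yy'$ is an edge of $G_0$, then all triangles around $y$ have one color, and the same is true of $y'$. They share a triangle, so the colors agree.

Otherwise, $y$ and $y'$ share a vortex bag $Y_i$. The bags containing $y$ form an interval of unmixed indices that contains both $i$ and $\ell(y)$. So $y$ has the color of $w_i$. The same holds for $y'$.

*Part 2.* Let $zz'$ be the given exit. By Part 1, it suffices to find the color of $z'$.

If $z'$ is in a vortex, then $\ell(z')$ is unmixed. We store the $O(1)$ maximal unmixed intervals and their colors, and look it up.

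Assume now that $z'$ is in no vortex. Then $zz'$ is an edge of $G_0$. Since $z'\notin B$, its color is that of the two triangles incident with $zz'$.

Call a vertex of $U_\varphi$ *special* if it belongs to $X_\varphi$ or has at least two children. There are $O(1)$ special vertices, and they divide $U_\varphi$ into $O(1)$ paths, called *segments*. For each $x\in X_\varphi$, we list the special vertices of $\pi(u,x)$ with their distances from $u$. The exit record then identifies either the special vertex equal to $z$ or the segment with $z$ in its interior.

Around a special vertex, the color changes $O(1)$ times. We store these changes, so the port of $zz'$ gives the answer when $z$ is special.

Now consider a segment. If none of its interior vertices belongs to $B$, then they are all outside $K$. By the proof of Part 1 they have one color, which is also the color of $z'$. We store this color.

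Suppose instead that an interior vertex $y$ belongs to $B$. Since $y\notin X_\varphi$, it is neither a rim vertex nor an end of an edge of $L\cup\{\varphi\}$. Every edge of $B$ at $y$ therefore belongs to $U_\varphi$. By parity, these are exactly the two edges of the segment at $y$. Repeating this argument along the segment shows that the whole segment lies in $B$, and that its interior vertices have degree two in $B$.

The surface is orientable, so the triangles on the left of this segment have one color and those on its right have the other. We store the left color. The cyclic order at $z$ of $zz'$ and the two arcs of $\pi(u,x)$ tells us on which side the exit lies. ∎

### 3.2 Search Trees

**Lemma 3.2.** *For every source $u$ and nonempty set $S$ of sites, there is a binary decision tree with $O(|S|)$ nodes and height $O(\log n)$ with the following properties. Each inner node asks for the color of the target with respect to one edge of $C_u$. Each leaf lists $O(1)$ sites. If $\pi(u,v)$ meets $S$, then the leaf reached by $v$ lists the first site on $\pi(u,v)$.*

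*Proof.* Mark the triangles $\operatorname{tri}(s)$ for $s\in S$, and let $C'$ be the minimal subtree of $C_u$ containing them. Call a node of $C'$ *important* if it is marked or has degree three in $C'$. Let $\Phi$ be the set of edges of $C'$ incident with important nodes. Then $|\Phi|=O(|S|)$. Every component of $C_u-\Phi$ contains at most one marked triangle and is incident with at most three edges of $\Phi$.

Contracting these components gives a tree of maximum degree three. Repeatedly splitting it at a balanced edge gives a decision tree of the required size and height, which finds the component $R$ containing $\operatorname{tri}(v)$.

The leaf for $R$ lists the sites $s$ with $\operatorname{tri}(s)\in R$. For each $\varphi\in\Phi$ incident with $R$ and each $x\in X_\varphi$, it also lists the first site on $\pi(u,x)$, if there is one. These are $O(1)$ sites.

Let $s$ be the first site on $\pi(u,v)$, and suppose that $\operatorname{tri}(s)\notin R$. Some $\varphi\in\Phi$ incident with $R$ gives $s$ and $v$ different colors. By Lemma 3.1, the path $\pi(s,v)$ contains a vertex $z$ of $\pi(u,x)$ for some $x\in X_\varphi$. Then $\pi(u,z)$ is a common prefix of $\pi(u,v)$ and $\pi(u,x)$, and it contains $s$. So $s$ is the first site on $\pi(u,x)$, and it is listed. ∎

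We call this the *search tree of $(u,S)$*. Every inner node stores the $O(1)$ words of Lemma 3.1 and the first site, if any, on each path $\pi(u,x)$ with $x\in X_\varphi$.

To pass an inner node, we need one of two things. An exit record for $v$ gives its color, and we descend to the corresponding child. A vertex $x\in X_\varphi$ with $v\in\pi(u,x)$ ends the search, since the first site on $\pi(u,x)$ is then the site we want.

### 3.3 Moving Across a Separator

An arbitrary shortest path may meet a fan many times. The next lemma selects a path that never returns to the fan after leaving it.

**Lemma 3.3.** *Let $U$ be a fan from $u$ to $X$, and let $S$ meet every path from $u$ to a vertex $y$. For $x\in X$, let $f_x$ be the first vertex of $\pi(u,x)$ in $S$, if it exists. Choose $f$ among the $f_x$ to minimize $d(u,f)+d(f,y)$. If no $f_x$ exists, choose any $f\in S$. Let $e$ be the last vertex of $\pi(f,y)$ in $S$.*

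*Then, for every $z\in\pi(e,y)\cap U$, the path $\pi(u,z)$ is $\pi(u,f)$ followed by $\pi(f,z)$. In particular, it passes through $e$, and the vertices of $\pi(e,y)$ in $U$ form a possibly empty prefix of $\pi(e,y)$.*

*Proof.* Let $z\in\pi(e,y)\cap\pi(u,x)$. The walk formed by $\pi(u,z)$ and $\pi(z,y)$ meets $S$. No vertex of $\pi(z,y)$ after $z$ belongs to $S$. Hence $f_x$ exists and lies on $\pi(u,z)$. By the choice of $f$,
$$d(u,f)+d(f,z)+d(z,y)=d(u,f)+d(f,y)\le d(u,f_x)+d(f_x,y)\le d(u,z)+d(z,y).$$
So $d(u,f)+d(f,z)\le d(u,z)$, and uniqueness of shortest paths gives the first claim. The remaining claims follow from $\pi(e,z)\subseteq\pi(u,z)\subseteq U$. ∎

## 4 The Distance Oracle

In this section we prove Theorem 1.1. Apply Lemma 2.3 with $b=\lceil(\log n)/(2t)\rceil$. Then
$$\rho\le 2n^{1/(2t)},\qquad H=O(\min\{t,\log n\}).$$
Every bag has a perfect hash table [14], so membership and positions in bags are found in constant time.

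### 4.1 Path Tables

A path $\pi(y,y')$ is *basic at $a$* if $y,y'\in Z_a$. It is a shortest path of the whole graph, and may visit any branch of $a$. For every such path we store:

1. Its length, its first arc and its last arc.
2. For each neighbor $a'$ of $a$, its first and last vertices in $Z_{a'}$, if any, with their distances from $y$.

For every node $a$ and $y\in Z_a$, we also store a tree $\tau(a,y)$ on $Z_a$, rooted at $y$. The parent of $y'$ is the preceding vertex of $Z_a$ on $\pi(y,y')$. These trees play the role of shortest path trees in dense distance graphs [13]. We equip them with linear-space structures for constant-time nearest common ancestor and level ancestor queries [18, 5].

An edge of $\tau(a,y)$ represents either a single arc or a path whose nonempty interior avoids $Z_a$. In the second case, we store the neighbor $a'$ that (T2) gives for this interior. The represented path is then basic at $a'$.

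All these tables use $O(\rho\sum_a|Z_a|^2)$ words.

Every shortest path $\pi(u,x)$ is a concatenation of at most $2H+1$ basic paths. To see this, follow the tree path from the home of $u$ to the home of $x$. At each tree edge $aa'$, cut the remaining part of $\pi(u,x)$ at a vertex of $Z_a\cap Z_{a'}$, which exists by (T1). We call the list of these cut vertices and nodes a *handle* for $\pi(u,x)$. It takes $O(H)$ words.

**Lemma 4.1.** *Given a handle for $P=\pi(u,x)$ and a node $a$, each of the following takes $H^{O(1)}$ time.*

1. *Find the first and last vertices of $P$ in $Z_a$ and their distances from $u$, or report that there are none.*
2. *Given $z\in Z_a$, decide whether $z\in P$. If so, return $d(u,z)$ and the arcs of $P$ incident with $z$.*

*Proof.* For Part 1, it suffices to treat each basic path of the handle separately. Suppose that $Q$ is basic at $a_0$, and let $a_0,\dots,a_r=a$ be the tree path to $a$. Let $f_i$ and $l_i$ be the first and last vertices of $Q$ in $Z_{a_i}$. Thus $f_0$ and $l_0$ are the ends of $Q$.

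Both ends of $Q$ lie in $Z_{a_0}$. By (T1), every vertex of $Q$ in $Z_{a_{i+1}}$ therefore lies on the subpath $\pi(f_i,l_i)$. This subpath is basic at $a_i$, so one table lookup gives $f_{i+1}$, $l_{i+1}$ and their offsets. If $Q$ misses some $Z_{a_i}$, then it also misses $Z_a$.

For Part 2, let $f$ and $l$ be the vertices found in Part 1. Then $z\in P$ if and only if they exist and $d(f,z)+d(z,l)=d(f,l)$. In that case $d(u,z)=d(u,f)+d(f,z)$.

Suppose that $z\ne x$, and that we want the arc of $P$ leaving $z$. If $z\ne l$, it is the stored first arc of $\pi(z,l)$. If $z=l$, the rest of $P$ avoids $Z_a$. By (T2), $z$ then belongs to the next bag toward the home of $x$, so we move there and repeat. At the home of $x$ the last vertex is $x\ne z$, so we make at most $2H$ moves. The arc entering $z$ is found symmetrically. ∎

### 4.2 Finding an Exit

**Lemma 4.2.** *Let $U$ be a fan from $u$ to a set $X$ of $O(1)$ vertices, given by handles for its paths. For any vertex $v$, in $H^{O(1)}$ time we can find either an $x\in X$ with $v\in\pi(u,x)$ or an exit record for $v$.*

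*Proof.* We first test whether $v\in U$, using Lemma 4.1 at the home of $v$. Assume that $v\notin U$. The procedure has two phases.

*Phase 1: reaching the fan.* We maintain a node $a$ and a vertex $y\in Z_a$ that has a path to $v$ avoiding $U$. Initially, $a$ is the home of $v$ and $y=v$.

If $u\in Z_a$, we set $e=u$ and start Phase 2. Otherwise, let $a'$ be the neighbor of $a$ toward the home of $u$, and set $S=Z_a\cap Z_{a'}$. By (T1), $S$ meets every path from $u$ to $y$. We compute the vertices of Lemma 3.3 as follows.

- By (T2), $f_x$ is the first vertex of $\pi(u,x)$ in $Z_a$. Lemma 4.1 gives $f_x$ and $d(u,f_x)$.
- The distances $d(f_x,y)$ are stored at $a$, so we can select $f$.
- By (T1), the last vertex of $\pi(f,y)$ in $Z_{a'}$ belongs to $S$. It is therefore $e$, and it is stored at $a$.

If $e\in U$, we start Phase 2. Otherwise, Lemma 3.3 shows that $\pi(e,y)$ avoids $U$. We replace $(a,y)$ by $(a',e)$ and repeat. Each repetition moves toward the home of $u$, so there are at most $2H$ of them.

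*Phase 2: isolating the arc.* We now have $e,y\in Z_a$ with these properties:

- $e\in U$, and $y$ has a path to $v$ avoiding $U$.
- For every $z\in\pi(e,y)\cap U$, the path $\pi(u,z)$ passes through $e$.

The second property is trivial when $e=u$, and follows from Lemma 3.3 otherwise. It implies that $U$ meets $\pi(e,y)$ in a nonempty proper prefix. Let $e'$ be the last vertex of this prefix in $Z_a$, and let $y'$ be the next vertex of $\pi(e,y)$ in $Z_a$.

To compute $e'$, consider each $x\in X$ with $e\in\pi(u,x)$. Find the last vertex $l_x$ of $\pi(u,x)$ in $Z_a$, and take the nearest common ancestor of $l_x$ and $y$ in $\tau(a,e)$. Each of these ancestors lies in $\pi(e,y)\cap U\cap Z_a$. Conversely, a path $\pi(u,x)$ containing $e'$ also passes through $e$, and $e'$ is then a common ancestor of $l_x$ and $y$. So $e'$ is the deepest of the computed ancestors. The vertex $y'$ is its child toward $y$, found by a level ancestor query.

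The path $\pi(y',y)$ avoids $U$, so the pair $(e',y')$ has both properties above. If $\pi(e',y')$ is a single arc, this arc is an exit for $v$, and Lemma 4.1 completes the exit record. Otherwise, we move to the neighbor $a'$ stored with this edge of $\tau(a,e)$, and repeat with $(e',y')$.

After such a move, all bags meeting the interior of the current path lie in the branch of $a$ at $a'$. Every later path is a subpath of this one, so the next move cannot return to $a$. The nodes visited therefore form a simple path in the decomposition tree. Hence Phase 2 also makes at most $2H$ moves.

Each step of either phase uses $O(1)$ table operations and calls to Lemma 4.1. ∎

### 4.3 Completing the Proof of Theorem 1.1

For every node $a$, every neighbor $a'$ with $Z_a\cap Z_{a'}\neq\emptyset$, and every $u\in Z_a$, we store the search tree of $(u,Z_a\cap Z_{a'})$. Each inner node also stores handles for the $O(1)$ paths of its fan. Together with the path tables, the space is
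$$O\Bigl(H\rho\sum_a|Z_a|^2\Bigr)=O(H^2\rho^2n\log^2n)=O(n^{1+1/t}\log^4n).$$
All stored objects can be computed in polynomial time from the shortest path trees of $G$.

For $u\in Z_a$, the procedure $\mathsf{Dist}(u,a,v)$ works as follows.

1. If $v\in Z_a$, return the stored distance $d(u,v)$.
2. Otherwise, let $a'$ be the neighbor of $a$ toward the home of $v$, and set $S=Z_a\cap Z_{a'}$.
3. Traverse the search tree of $(u,S)$, using Lemma 4.2 and Lemma 3.1 at each inner node. This yields a set $S'\subseteq S$ of $O(1)$ candidates.
4. Return $\min_{s\in S'}\bigl(d(u,s)+\mathsf{Dist}(s,a',v)\bigr)$, where $d(u,s)$ is read from the table of $a$.

A query starts with $a$ equal to the home of $u$.

We prove correctness by induction on the tree distance from $a$ to the home of $v$. By (T1), $\pi(u,v)$ meets $S$. By Lemma 3.2 and the discussion following it, $S'$ contains a vertex of this path. By induction, the term of that vertex in Step 4 equals $d(u,v)$. Every other term is at least $d(u,v)$ by the triangle inequality.

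### 4.4 Query Time Analysis

Step 3 visits $O(\log n)$ nodes of a search tree and spends $H^{O(1)}$ time at each. It makes no call to $\mathsf{Dist}$. Step 4 makes $O(1)$ recursive calls, and the recursion has depth at most $2H$. The total time is
$$2^{O(H)}H^{O(1)}\log n=2^{O(t)}\log n.$$
With Lemma 2.2, this proves Theorem 1.1. ∎

## 5 Distance Labeling

In this section we prove Theorem 1.2. A query now searches a single separator. It has no access to the path tables, so it finds exits from labels of shortest path trees.

### 5.1 Labels for Shortest Path Trees

We use the following result of [4, 3], in the form stated in [15]. Every rooted $n$-vertex tree has a heavy path decomposition with at most $\log n$ light edges on each root path, together with labels of $O(\log n)$ bits. From the labels of two vertices, the number of light edges above their nearest common ancestor can be computed in constant time.

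Let $T_s$ be the shortest path tree of $G$ rooted at $s$.

**Lemma 5.1.** *The vertices of $T_s$ have labels of $O(\log n)$ words such that the labels of $v$ and $x$ determine, in constant time, their nearest common ancestor $z$, the distance $d(s,z)$, and the arcs incident with $z$ on both $\pi(s,v)$ and $\pi(s,x)$.*

*Proof.* The label of $v$ contains the label cited above and an array with one entry for each heavy path met by $\pi(s,v)$. An entry holds the last vertex of $\pi(s,v)$ on that heavy path and its distance from $s$. It also holds, when they exist, the arc entering this vertex, the heavy arc leaving it, and the arc of $\pi(s,v)$ leaving it.

The number of light edges above $z$ selects one entry in each array. The vertex of the two that is closer to $s$ is $z$. If the two vertices differ, the path to the farther one leaves $z$ by its heavy arc. All the required data is thus in these two entries. ∎

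### 5.2 The Scheme

Apply Lemma 2.3 with $b=1$. The decomposition has height $O(\log n)$, and every bag has $\tilde O(\sqrt n)$ vertices.

The label of a vertex $y$ lists the ancestors of its home, including the home itself. For each such node $a$, set $S=Z_a$ and name the sites by their positions in $S$. The label contains the following.

1. The search tree of $(y,S)$. For every path $\pi(y,x)$ of every fan in this tree, we store its first site $f_x$, if it exists. With it we store the arc of the path entering $f_x$, if any, and the label of $x$ in $T_{f_x}$.
2. For every site $s$, the distance $d(y,s)$ and the preorder number of $\operatorname{tri}(s)$ in a fixed rooting of $C_y$. Each inner node of the search tree stores the preorder interval of the lower side of its edge $\varphi$. This gives the color of any site in constant time.
3. For every site $s$, the distance $d(s,y)$, the label of $y$ in $T_s$, the last site $e$ on $\pi(s,y)$, and the distance $d(s,e)$.

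This takes $O(|Z_a|\log n)$ words for the node $a$, and $\tilde O(\sqrt n)$ words in total.

### 5.3 Query Time Analysis

Given the labels of $u$ and $v$, we find the nearest common ancestor $a$ of their homes in $O(\log n)$ time. By (T1), the set $S=Z_a$ meets every path from $u$ to $v$. We traverse the search tree of $(u,S)$.

Consider an inner node with fan $U$. The two labels give the vertices $f$ and $e$ of Lemma 3.3, with $y=v$, in constant time. If no $f_x$ exists, then $e\notin U$. By Lemma 3.3, $\pi(e,v)$ then avoids $U$, and $v$ has the color of the site $e$.

Otherwise, apply Lemma 5.1 in $T_f$ to $v$ and each $x$ with $f_x=f$. Let $z$ be the resulting ancestor farthest from $f$. It lies on $\pi(f,v)$ and in $U$.

By Lemma 3.3, every fan path that meets $\pi(e,v)$ passes through $f$ and follows $\pi(f,v)$ up to the meeting vertex. Its first site is $f$, because $\pi(u,f)$ contains no other site. Hence every vertex of $\pi(e,v)\cap U$ occurs no later than $z$ on $\pi(f,v)$. Comparing $d(f,z)$ with $d(f,e)$ and $d(f,v)$ distinguishes three cases.

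- If $z$ strictly precedes $e$, then $\pi(e,v)$ avoids $U$. So $v$ has the color of $e$.
- If $z=v$, then $v\in U$ and $f$ is the first site on $\pi(u,v)$. The search ends.
- Otherwise, the arc of $\pi(f,v)$ leaving $z$ is an exit for $v$. We have $d(u,z)=d(u,f)+d(f,z)$. Lemma 5.1 gives the arcs of the fan path at $z$, except for the entering arc when $z=f$, which is stored separately. Lemma 3.1 then gives the color of $v$.

Each inner node thus takes constant time. After $O(\log n)$ steps we have $O(1)$ sites, one of which lies on $\pi(u,v)$. We return the minimum of $d(u,s)+d(s,v)$ over these sites. With Lemma 2.2, this proves Theorem 1.2. ∎

## References

[1] I. Abraham and C. Gavoille. Object location using path separators. *PODC*, 2006.

[2] N. Alon, P. Seymour, and R. Thomas. A separator theorem for nonplanar graphs. *J. Amer. Math. Soc.*, 1990.

[3] S. Alstrup, I. L. Gørtz, E. B. Halvorsen, and E. Porat. Distance labeling schemes for trees. *ICALP*, 2016.

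[4] S. Alstrup, E. B. Halvorsen, and K. G. Larsen. Near-optimal labeling schemes for nearest common ancestors. *SODA*, 2014.

[5] M. A. Bender and M. Farach-Colton. The level ancestor problem simplified. *Theoret. Comput. Sci.*, 2004.

[6] S. Cabello. Subquadratic algorithms for the diameter and the sum of pairwise distances in planar graphs. *SODA*, 2017.

[7] P. Charalampopoulos, P. Gawrychowski, Y. Long, S. Mozes, S. Pettie, O. Weimann, and C. Wulff-Nilsen. Almost optimal exact distance oracles for planar graphs. *J. ACM*, 2023.

[8] P. Charalampopoulos, P. Gawrychowski, S. Mozes, and O. Weimann. Almost optimal distance oracles for planar graphs. *STOC*, 2019.

[9] V. Cohen-Addad, S. Dahlgaard, and C. Wulff-Nilsen. Fast and compact exact distance oracle for planar graphs. *FOCS*, 2017.

[10] E. D. Demaine, M. Hajiaghayi, and K. Kawarabayashi. Algorithmic graph minor theory: decomposition, approximation, and coloring. *FOCS*, 2005.

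[11] V. Dujmović, P. Morin, and D. R. Wood. Layered separators in minor-closed graph classes with applications. *J. Combin. Theory Ser. B*, 2017.

[12] D. Eppstein. Dynamic generators of topologically embedded graphs. *SODA*, 2003.

[13] J. Fakcharoenphol and S. Rao. Planar graphs, negative weight edges, shortest paths, and near linear time. *J. Comput. Syst. Sci.*, 2006.

[14] M. L. Fredman, J. Komlós, and E. Szemerédi. Storing a sparse table with $O(1)$ worst case access time. *J. ACM*, 1984.

[15] O. Freedman, P. Gawrychowski, P. K. Nicholson, and O. Weimann. Optimal distance labeling schemes for trees. *PODC*, 2017. arXiv:1608.00212.

[16] C. Gavoille, D. Peleg, S. Pérennes, and R. Raz. Distance labeling in graphs. *J. Algorithms*, 2004.

[17] P. Gawrychowski, S. Mozes, O. Weimann, and C. Wulff-Nilsen. Better tradeoffs for exact distance oracles in planar graphs. *SODA*, 2018.

[18] D. Harel and R. E. Tarjan. Fast algorithms for finding nearest common ancestors. *SIAM J. Comput.*, 1984.

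[19] G. Joret and D. R. Wood. Complete graph minors and the graph minor structure theorem. *J. Combin. Theory Ser. B*, 2013.

[20] A. Karczmarz and D. W. Zheng. Subquadratic algorithms in minor-free digraphs: (weighted) distance oracles, decremental reachability, and more. *SODA*, 2025.

[21] H. Le and C. Wulff-Nilsen. VC set systems in minor-free (di)graphs and applications. *SODA*, 2024.

[22] Y. Long and S. Pettie. Planar distance oracles with better time-space tradeoffs. *SODA*, 2021.

[23] S. Mozes and D. Prigan. Distances in planar graphs are almost for free! arXiv:2603.26313, 2026.

[24] K. Mulmuley, U. V. Vazirani, and V. V. Vazirani. Matching is as easy as matrix inversion. *Combinatorica*, 1987.

[25] D. Peleg. Proximity-preserving labeling schemes. *J. Graph Theory*, 2000.

[26] N. Robertson and P. D. Seymour. Graph minors. X. Obstructions to tree-decomposition. *J. Combin. Theory Ser. B*, 1991.

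[27] N. Robertson and P. D. Seymour. Graph minors. XVI. Excluding a non-planar graph. *J. Combin. Theory Ser. B*, 2003.

[28] M. Thorup. Compact oracles for reachability and approximate distances in planar digraphs. *J. ACM*, 2004.
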